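\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[top=1.3in,bottom=1in,left=1in,right=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ddbar}{\mathrm{i}\partial\overline{\partial}}

\title{Fundamental groups of locally conformally K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

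\begin{document}

\begin{abstract}
We prove that for every finitely presented group $G$ and every $n\geq 11$ there is a compact {\it locally conformally K\"ahler} (lcK) manifold of complex dimension $n$ with fundamental group $G\times\Z$. The factor $\Z$ carries the Lee class and cannot be omitted in general. Like Oeljeklaus-Toma manifolds, the examples come from the units of a number field. Here the units are combined with an arithmetic hyperbolic lattice, and the resulting torus bundle is closed up by toric divisors. The same construction gives compact lcK manifolds that retract onto closed real hyperbolic manifolds of any dimension. In every complex dimension $n\geq3$ it also gives lcK manifolds that are not bimeromorphic to an lcK manifold with potential, to a Kato manifold or to an Oeljeklaus-Toma manifold.
\end{abstract}

\maketitle

\section{Introduction}

A Hermitian metric $\omega$ is {\it locally conformally K\"ahler} (lcK) if $d\omega=\theta\wedge\omega$ for a closed one-form $\theta$, the {\it Lee form}. It is {\it strict} if $\theta$ is not exact. A manifold is strict lcK exactly when it has a Galois covering with a K\"ahler metric on which the deck group acts by homotheties, not all of them isometries. Ever since the work of Vaisman \cite{Vai}, a basic problem has been to understand what such a metric imposes on the topology of a compact manifold. Oeljeklaus and Toma \cite{OT} disproved Vaisman's conjecture on the Betti numbers by means of manifolds attached to number fields. The interplay between their arithmetic and their special Hermitian metrics was developed further by Otiman \cite{Ot}.

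As pointed out in \cite{Ot}, the subject is short of examples. Up to modifications, the standard compact strict lcK manifolds of complex dimension at least three form three families (see \cite{OV}), and their fundamental groups are very special. Manifolds with potential are diffeomorphic to Vaisman manifolds and have odd first Betti number. Kato manifolds have fundamental group $\Z$ \cite{Ka}. Oeljeklaus-Toma (OT) manifolds have non-abelian, metabelian fundamental group. Moreover, Kokarev and Kotschick \cite{KK} showed that restrictions of K\"ahler type hold for the fundamental groups of pluricanonical lcK manifolds. On the other hand, every finitely presented group is the fundamental group of a compact complex manifold, by Taubes \cite{Ta}, and of a compact symplectic manifold, by Gompf \cite{Go}. We prove that, apart from the factor $\Z$ needed to support the Lee class, the same is true of lcK manifolds. We first describe the input of the construction.

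\subsection{Definition of admissible data}
An OT manifold is a quotient of $\mathbb{H}^s\times\C^t$ by $U\ltimes\mathcal{O}_K$, where $\mathbb H$ is the upper half-plane, $K$ is a number field and $U$ is a group of units. It is a torus bundle over the quotient of the cone $\R^s_{>0}$ by $U$. We allow more general cones and non-abelian groups.

\begin{definition}\label{adm}
An {\it admissible datum} consists of:
\begin{itemize}
\item a lattice $M_0$, a splitting $M_0\otimes\R=V\oplus W$ into non-zero subspaces, and a Euclidean norm on $W$;
\item a non-empty open convex cone $C\subset V$ and a smooth function $N\colon C\to\R_{>0}$;
\item a group $\Gamma$ with homomorphisms $L\colon\Gamma\to GL(M_0)$ and $\chi\colon\Gamma\to\R_{>0}$.
\end{itemize}
We let $\Gamma$ act on $M_0\otimes\R$ by
\begin{equation}\label{action}
\gamma\cdot\xi:=\chi(\gamma)L(\gamma)\xi,
\end{equation}
and we require the following.
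\begin{enumerate}
\item[(A1)] The action preserves $V$, $W$ and $C$, and is properly discontinuous and cocompact on $C$.
\item[(A2)] $N(\gamma\cdot x)=\chi(\gamma)N(x)$ for $x\in C$, and $|\gamma\cdot w|^2=\chi(\gamma)|w|^2$ for $w\in W$.
\item[(A3)] For some $p>1$, the Hessian of $N^p$ is negative definite everywhere on $C$.
\end{enumerate}
\end{definition}

The character $\chi$ is never trivial: otherwise $N^p$ would attain a minimum on $C$, contradicting (A3). We write $\Tor(\Gamma)$ for the normal subgroup generated by the elements of finite order. It lies in $\ker\chi$. Theorem \ref{construction} below turns an admissible datum into a compact strict lcK manifold with fundamental group $\Gamma/\Tor(\Gamma)$.

\subsection{The topology of lcK manifolds}
Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be a finitely presented group and let $n\geq 11$. There is a compact strict lcK manifold $X$ of complex dimension $n$ with
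\[
\pi_1(X)\cong G\times\Z .
\]
Its Lee class is a real multiple of the projection onto $\Z$, so its minimal K\"ahler covering has fundamental group $G$.
\end{theorem}

The factor $\Z$ cannot be dropped. If $G$ has finite abelianization, a compact lcK manifold with fundamental group $G$ has exact Lee form and is therefore K\"ahler. This is impossible already for $G=\Z/2*\Z/2$, since a double covering would have $b_1=1$. The splitting of $\pi_1(X)$ does not come from a splitting of $X$, because a product of compact complex manifolds of positive dimension is never strict lcK \cite{St}.

Carlson and Toledo \cite{CT} proved that a continuous map from a compact K\"ahler manifold to a closed real hyperbolic manifold is zero on rational homology in degrees greater than two. Nothing of the kind holds for lcK manifolds.

\begin{theorem}\label{hyp}
For every $m\geq2$ there are a closed real hyperbolic $m$-manifold $B$ and a compact strict lcK manifold $X$ of complex dimension $2m+2$ such that $B\times S^1$ is a retract of $X$ and $\pi_1(X)\cong\pi_1(B)\times\Z$.
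\end{theorem}

New examples appear already in complex dimension three. Recall that the {\it lcK rank} of a metric is the rank of the group of periods of its Lee form.

\begin{theorem}\label{abelian}
For all $1\leq s\leq n-1$ there is a compact lcK manifold of complex dimension $n$ with fundamental group $\Z^s$ and lcK rank $s$.
\end{theorem}

The proofs draw on several earlier ideas. Compact quotients of open subsets of infinite toric varieties go back to the Inoue-Hirzebruch surfaces \cite{In}. They were constructed in higher dimension from totally real fields by Sankaran \cite{Sa} (see also \cite{BO}), and the complex manifolds in Theorem \ref{abelian} are of this kind. Tsuchihashi \cite{Ts} built cusp singularities from non-abelian groups acting on convex cones. LcK metrics were known on Inoue-Hirzebruch surfaces \cite{FP,Br} and on many toric Kato manifolds \cite{IOPR}, all with fundamental group $\Z$. We work with moment polyhedra instead of fans, and obtain the metric from a symplectic potential as in Guillemin \cite{Gu} and Abreu \cite{Ab}. The group $G$ enters through the theorem of Panov and Petrunin \cite{PP} on hyperbolic $3$-orbifolds, which is a tool they developed to reprove the theorem of Taubes.

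Using orbifolds creates a difficulty specific to lcK geometry. Blowing up a submanifold on which the induced metric is strict lcK destroys the lcK property in general \cite{OVV}, and the obvious fixed loci of our torsion elements carry the Lee class. We get around this by twisting the action with translations of the torus fibres. After the twist every element of finite order still has a fixed point, but all fixed points lie on compact divisors of the K\"ahler covering.

Section \ref{secpoly} contains the convex geometry. In Section \ref{seclck} we construct the manifolds and their metrics and prove Theorem \ref{abelian}. Theorems \ref{main} and \ref{hyp} are proved in Section \ref{secgroups}.

\section{Preliminaries: The invariant polyhedron}\label{secpoly}

Fix an admissible datum and an integer $k\geq0$. Put $M:=M_0\oplus\Z^k$, let $n$ be its rank and let $M^*:=\operatorname{Hom}(M,\Z)$. Extend $L$ by the identity on $\Z^k$, and let $\Gamma$ act on $M_\R:=M\otimes\R=V\oplus W\oplus\R^k$ by \eqref{action}. We write $\xi=(x,w,v)$, so that $\gamma$ multiplies $v$ by $\chi(\gamma)$. The convex open set
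\[
\Omega:=C\times W\times\R^k
\]
is invariant, and the action on it is properly discontinuous. We identify $C$ with $C\times\{0\}\times\{0\}$ and regard $N$ as a function on $\Omega$. Boundaries, closedness and local finiteness are understood relative to $\Omega$. We shall repeatedly use that finitely many $\Gamma$-orbits of compact subsets of $\Omega$ form a locally finite family.

An affine function $\ell(\xi)=\langle\nu,\xi\rangle+c$ is called {\it integral} if $\nu\in M^*\setminus\{0\}$, and {\it primitive} if moreover $\nu$ is primitive. The constant $c$ may be any real number. We let $\Gamma$ act on affine functions by
\[
(\gamma\ell)(\xi):=\chi(\gamma)\,\ell(\gamma^{-1}\cdot\xi)=\langle L^*(\gamma)\nu,\xi\rangle+\chi(\gamma)c,
\]
where $L^*(\gamma)$ is the inverse transpose of $L(\gamma)$. This action preserves both notions.

\begin{lemma}\label{cap}
Let $S\subset\Omega$ be closed and convex, and let $\ell$ be an affine function with $\ell\geq0$ on $S$. Assume that $Z:=S\cap\{\ell=0\}$ is compact and non-empty, and let $D\subset\Omega$ be a compact neighbourhood of $Z$. Then $S\cap\{\ell'\leq0\}\subset D$ for every affine function $\ell'$ close enough to $\ell$.
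\end{lemma}

\begin{proof}
Choose $\delta>0$ with $\ell\geq3\delta$ on the compact set $S\cap\partial D$, and suppose that $|\ell'-\ell|<\delta$ on $D$. Let $\xi_0\in Z$ and $\xi\in S\setminus D$. The segment from $\xi_0$ to $\xi$ meets $S\cap\partial D$, where $\ell'>2\delta>\ell'(\xi_0)$. Hence $\ell'(\xi)>2\delta$.
\end{proof}

\begin{proposition}\label{poly}
There are a closed, convex, $\Gamma$-invariant set $P\subset\Omega$ and a $\Gamma$-invariant non-empty family $(\ell_a)$ of primitive affine functions, non-negative on $P$ and with linear parts $\nu_a$, such that:
\begin{enumerate}
\item $P/\Gamma$ is compact and $C$ lies in the interior $P^\circ$ of $P$;
\item the sets $P_a:=P\cap\{\ell_a=0\}$ are compact and non-empty, and there are finitely many orbits of indices $a$;
\item for each $\xi\in P$, the vectors $\nu_a$ with $\ell_a(\xi)=0$ are linearly independent, and near $\xi$ the set $P$ is defined by the corresponding inequalities $\ell_a\geq0$.
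\end{enumerate}
\end{proposition}

\begin{proof}
{\it Step 1: an invariant polyhedron.} With $p$ as in (A3), the function
\[
\Phi(x,w,v):=N(x)^p-|w|^{2p}-|v|^p
\]
is strictly concave on $\Omega$, and $\Phi(\gamma\cdot\xi)=\chi(\gamma)^p\Phi(\xi)$. So $Q:=\{\Phi\geq0\}$ is closed, convex and invariant, and contains $C$ in its interior. The projection $Q\to C$ is proper, hence $Q/\Gamma$ is compact.

Let $\xi_0\in\partial Q$. By strict concavity, a supporting affine function at $\xi_0$ vanishes on $Q$ only at $\xi_0$. Perturb it so that its linear part is rational and its value at $\xi_0$ is negative, and clear denominators. By Lemma \ref{cap} we obtain an integral $\ell$ with $\ell(\xi_0)<0$ such that $Q\cap\{\ell\leq0\}$ is compact and disjoint from $C$. Since $\partial Q/\Gamma$ is compact, there are finitely many such functions $\ell^1,\dots,\ell^r$ for which the sets $\{\gamma\ell^i<0\}$ cover $\partial Q$. Define
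\[
R:=Q\cap\bigcap_{\gamma,i}\{\gamma\ell^i\geq0\}.
\]
This set is closed, convex and invariant. It contains $C$ in its interior and is contained in the interior of $Q$. The compact sets $Q\cap\{\gamma\ell^i\leq0\}$ form a locally finite family, so $R$ is defined near each of its points by finitely many integral inequalities. Each facet of $R$ lies in one of these compact sets. Therefore the proper faces of $R$ are compact polytopes, they form a locally finite family, and they fall into finitely many orbits.

{\it Step 2: making it simple.} Below, a face means a non-empty proper face of $R$. For a facet $E$, let $\ell_E$ be the primitive affine function that vanishes on $E$ and is non-negative on $R$. For any face $E$, let $\ell_E$ be the sum of the functions attached to the facets containing $E$, and let $s_E:=\min_E N$. Then $\ell_E$ vanishes on $R$ exactly along $E$, and
\[
\ell_{\gamma E}=\gamma\ell_E,\qquad s_{\gamma E}=\chi(\gamma)s_E .
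\]
By Lemma \ref{cap} there is $\delta>0$ such that all the sets $R\cap\{\ell_E\leq\delta s_E\}$ are compact and disjoint from $C$. Up to $\Gamma$, only finitely many pairs of them intersect.

We choose $\delta_0,\dots,\delta_{n-2}\in(0,\delta)$ successively, and put $\delta_{n-1}:=0$. Let $R_0:=R$ and
\[
R_{j+1}:=R_j\cap\bigcap_{\dim E=j}\{\ell_E\geq\delta_js_E\},\qquad
K_E:=R_j\cap\{\ell_E\leq\delta_js_E\}\quad(\dim E=j).
\]
The choice is made so that, for every face $E$ of dimension $j$:
\begin{enumerate}
\item[(a)] $K_E\cap E'=\emptyset$ for every face $E'$ that does not contain $E$;
\item[(b)] $K_E\cap K_{E'}=\emptyset$ for every face $E'\not\subset E$ with $\dim E'\leq j$.
\end{enumerate}
To see that this is possible, note that $R_j$ misses all faces of dimension less than $j$, and that the compact set $K_E$ decreases to $E\cap R_j$ as $\delta_j\to0$. If $E\not\subset E'$, then $E\cap E'$ is empty or has dimension less than $j$, so $E\cap E'\cap R_j=\emptyset$. This gives (a), and also (b) when $\dim E'=j$, for $\delta_j=0$ and for all small $\delta_j>0$. When $\dim E'<j$, condition (b) follows in the same way from $K_{E'}\cap E=\emptyset$, which is (a) for $E'$.

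Let $P:=R_{n-1}$. It satisfies (1), and it is locally defined by finitely many of the inequalities $\ell_E\geq\delta_{\dim E}s_E$. If equality holds at $\xi\in P$, then $\xi\in K_E$. By (b), the faces for which equality holds at $\xi$ form a chain $E_1\subsetneq\dots\subsetneq E_r$. The functions $\ell_{E_{i+1}},\dots,\ell_{E_r}$ are constant on $E_{i+1}$, while $\ell_{E_i}$ is not. Hence the linear parts of $\ell_{E_1},\dots,\ell_{E_r}$ are independent.

We take as $(\ell_a)$ the primitive positive multiples of those functions $\ell_E-\delta_{\dim E}s_E$ that vanish somewhere on $P$. The family is non-empty because the fibres of $P\to C$ are compact and $W\neq0$.
\end{proof}

We call $a$ {\it active} at $\xi$ if $\ell_a(\xi)=0$. At an extreme point of a facet $P_a$ there are $n$ active indices, and we call such a point a {\it vertex}. In particular, $P$ has vertices.

\begin{lemma}\label{potential}
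There is a smooth function $F$ on $P^\circ$ with positive definite Hessian such that
\begin{equation}\label{Fequiv}
F(\gamma\cdot\xi)=\chi(\gamma)F(\xi),
\end{equation}
and such that, near each $\xi_0\in P$,
\begin{equation}\label{Fbdry}
F=\tfrac12\sum_{a\ \mathrm{active\ at}\ \xi_0}\ell_a\log\ell_a+F_1,
\end{equation}
where $F_1$ is smooth near $\xi_0$ and has positive definite Hessian.
\end{lemma}

\begin{proof}
The function
\[
F_0(x,w,v):=-N(x)+|w|^2+\frac{|v|^2}{N(x)}
\]
satisfies \eqref{Fequiv} by (A2). By (A3), the Hessian of $N=(N^p)^{1/p}$ is negative definite. The last term is convex, since $(v,y)\mapsto|v|^2/y$ is convex for $y>0$ and decreasing in $y$. So all three terms are convex. A null vector of the Hessian of $F_0$ must have zero $x$-component and zero $w$-component, and then also zero $v$-component. Thus this Hessian is positive definite on $\Omega$.

Choose a smooth convex function $\varrho$ on $(0,\infty)$ that vanishes on $[1,\infty)$ and satisfies $\varrho''(y)=1/(2y)$ near $0$. Put $s_a:=\delta\min_{P_a}N$, where $\delta>0$ is so small that all the sets $P\cap\{\ell_a\leq s_a\}$ are compact (Lemma \ref{cap}). Then
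\[
F:=F_0+\sum_a s_a\,\varrho(\ell_a/s_a)
\]
is a locally finite sum on $P$ and satisfies \eqref{Fequiv}. Near $\xi_0$, each inactive term is smooth and convex, and each active term differs from $\frac12\ell_a\log\ell_a$ by an affine function.
\end{proof}

\section{Locally conformally K\"ahler metrics}\label{seclck}

We keep the notation of Section \ref{secpoly}. Let $T:=M^*_\R/2\pi M^*$. It contains $(\R/2\pi\Z)^k$ as a direct factor, on which $L^*$ is trivial. We fix a homomorphism
\begin{equation}\label{twist}
t\colon\Gamma\to(\R/2\pi\Z)^k\quad\text{with $t(\gamma)\neq0$ for every $\gamma\neq1$ of finite order.}
\end{equation}
If $\Gamma$ is torsion-free, one may take $t=0$ and any $k\geq0$.

For $\xi\in P$, let $T_\xi\subset T$ be the subtorus whose Lie algebra is spanned by the $\nu_a$ with $a$ active at $\xi$. As for compact toric orbifolds \cite{LT}, define
\[
Y:=(P\times T)/\!\sim,\qquad(\xi,\vartheta)\sim(\xi,\vartheta')\iff\vartheta-\vartheta'\in T_\xi .
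\]
The projection $\mu\colon Y\to P$ is proper. We put $Y^\circ:=P^\circ\times T$ and $D_a:=\mu^{-1}(P_a)$. The formula
\begin{equation}\label{actionY}
\gamma\cdot(\xi,\vartheta):=\bigl(\gamma\cdot\xi,\ L^*(\gamma)\vartheta+t(\gamma)\bigr)
\end{equation}
defines an action of $\Gamma$ on $Y$, which is properly discontinuous and cocompact. It is free on $Y^\circ$. Indeed, an element $\gamma\neq1$ fixing a point of $P$ has finite order, so it acts on the factor $(\R/2\pi\Z)^k$ by a non-zero translation.

\begin{lemma}\label{orbifold}
The space $Y$ is a connected normal complex space of dimension $n$, on which $\Gamma$ acts holomorphically. The $D_a$ are compact analytic hypersurfaces. Their complement $Y^\circ$ is smooth and carries a K\"ahler form $\omega$ with $\gamma^*\omega=\chi(\gamma)\omega$. Moreover, every point of $Y/\ker\chi$ has a neighbourhood of the form $U/H$, where $U$ is a complex manifold, $H$ is a finite group of automorphisms, and the pull-back of $\omega$ extends to a K\"ahler form on $U$.
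\end{lemma}

\begin{proof}
Since $F$ has positive definite Hessian, the map
\[
\zeta:=dF(\xi)+\ii\vartheta\colon\ Y^\circ\to(M^*\otimes\C)/2\pi\ii M^*
\]
is a local diffeomorphism. It defines a complex structure on $Y^\circ$. Put $\omega:=\langle d\xi\wedge d\vartheta\rangle$. In dual linear coordinates, with $(F^{ij})$ the inverse of the Hessian,
\[
\omega=\frac{\ii}{2}\sum_{i,j}F^{ij}\,d\zeta_i\wedge d\overline{\zeta}_j,
\]
so $\omega$ is a K\"ahler form. Differentiating \eqref{Fequiv} gives $dF(\gamma\cdot\xi)=L^*(\gamma)\,dF(\xi)$. Hence $\gamma$ acts by $\zeta\mapsto L^*(\gamma)\zeta+\ii\,t(\gamma)$, which is holomorphic. By \eqref{action} and \eqref{actionY}, $\gamma^*\omega=\chi(\gamma)\omega$.

Now let $\xi_0\in P$ have active indices $1,\dots,r$. Complete $\nu_1,\dots,\nu_r$ to a basis $\nu_1,\dots,\nu_n$ of a finite index sublattice $M'\subset M^*$. The torus $T':=M^*_\R/2\pi M'$ covers $T$, with finite kernel $H'$. We use the coordinates $x_a:=\ell_a$ for $a\leq r$, $x_b:=\langle\nu_b,\xi\rangle$ for $b>r$, and $\vartheta=\sum_i\vartheta_i\nu_i$ on $T'$. Put $z_a:=\sqrt{2x_a}\,e^{\ii\vartheta_a}$ for $a\leq r$. Over a small neighbourhood of $\xi_0$, the space $Y$ is the quotient by $H'$ of an open set $U'\subset\C^r\times(\R\times S^1)^{n-r}$ with coordinates $(z_a,x_b,\vartheta_b)$. By \eqref{Fbdry},
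\[
e^{\zeta_a}=\sqrt{e/2}\;z_a\,e^{\partial_aF_1}\quad(a\leq r),\qquad
\zeta_b=\partial_bF_1+\ii\vartheta_b\quad(b>r).
\]
These expressions are smooth on $U'$, because $x_a=|z_a|^2/2$. Where $z=0$, their Jacobian is block diagonal, and it is invertible since $(\partial_b\partial_cF_1)_{b,c>r}$ is positive definite. After shrinking the neighbourhood of $\xi_0$, they define a complex structure on $U'$. It is $H'$-invariant, it extends the one over $P^\circ$, and $\{z_a=0\}$ is a complex hypersurface. The form
\[
\omega=\frac{\ii}{2}\sum_{a\leq r}dz_a\wedge d\overline z_a+\sum_{b>r}dx_b\wedge d\vartheta_b
\]
is smooth and non-degenerate on $U'$. By continuity it is a semipositive $(1,1)$-form, so it is K\"ahler.

The quotients $U'/H'$ are normal. The transition maps between them, and the elements of $\Gamma$, are homeomorphisms that are holomorphic on $Y^\circ$. They are holomorphic everywhere by the Riemann extension theorem.

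Finally, each $\nu_a$ is primitive, so the circle it generates in $T'$ injects into $T$. Hence $H'$ acts freely outside a set of complex codimension at least two. A germ of $Y$ is thus $U/H''$, with $U$ a ball and $H''$ acting freely in codimension one. Every automorphism of this germ lifts to $U$: it lifts to the simply connected set on which $H''$ acts freely, and the lift extends by Hartogs' theorem. The stabilizer in $\Gamma$ of a point of $Y$ is finite, hence contained in $\ker\chi$. Its lifts form the required group $H$.
\end{proof}

We shall use a theorem of Armstrong \cite{Ar}. If a group acts properly discontinuously on a path connected, simply connected, locally compact metrizable space, then the fundamental group of the orbit space is the quotient of the group by the subgroup generated by the elements with a fixed point.

\begin{lemma}\label{pione}
The space $Y$ is simply connected, and $\pi_1(Y/\Gamma)\cong\Gamma/\Tor(\Gamma)$.
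\end{lemma}

\begin{proof}
As $Y$ is normal and $Y\setminus Y^\circ$ is a proper analytic subset, the map $\pi_1(Y^\circ)\to\pi_1(Y)$ is onto. Since $P^\circ$ is convex, every loop in $Y^\circ$ can be deformed into a fibre of $\mu$. It is then contracted by moving the fibre to a vertex of $P$. Thus $Y$ is simply connected.

Elements with a fixed point have finite order. By Armstrong's theorem, it remains to show that every $\gamma\neq1$ of finite order has a fixed point in $Y$. For such an element $\chi(\gamma)=1$, and $k\geq1$ by \eqref{twist}. Let $\Pi\subset M_\R$ be the fixed subspace of $\gamma$. It contains $\R^k$ and, by averaging, a point $x\in C$. The set $P\cap(x+\R^k)$ is compact and non-empty, so $\Pi$ meets some facet $P_a$.

Let $\xi$ be an extreme point of the compact convex set $P_a\cap\Pi$, and let $\Pi'\subset M_\R$ be the common kernel of the $\nu_b$ with $b$ active at $\xi$. Then $\gamma$ preserves $\Pi'$, and $\Pi\cap\Pi'=0$ because $\xi$ is extreme. The fibre $\mu^{-1}(\xi)=T/T_\xi$ is a torus whose Lie algebra is dual to $\Pi'$. So $\gamma$ acts on it by an affine map whose linear part does not have the eigenvalue $1$. Such a map of a torus has a fixed point.
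\end{proof}

The next lemma resolves the singularities. Its blow-up step adapts the argument for smooth lcK manifolds in \cite{OVV}, and its last step is Richberg's regularization, used as in Varouchas \cite{Va}. If a subgroup $A\subset\R_{>0}$ acts on a space, we call a function, form or current $\eta$ {\it automorphic} when $\alpha^*\eta=\alpha\,\eta$ for all $\alpha\in A$.

\begin{lemma}\label{resolution}
Let a subgroup $A\subset\R_{>0}$ act freely, properly discontinuously and cocompactly by automorphisms on a connected normal complex space $\hat X_0$. Assume the following.
\begin{enumerate}
\item There is an invariant, locally finite family of compact nowhere dense analytic subsets, whose complement $O$ is smooth and carries an automorphic K\"ahler form $\omega$.
\item Locally $\hat X_0=U/H$, with $U$ smooth and $H$ finite, and the pull-back of $\omega$ extends to a K\"ahler form on $U$.
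\end{enumerate}
Then $X_0:=\hat X_0/A$ has a resolution $X\to X_0$, which is an isomorphism over $O/A$, such that the induced $A$-covering $\hat X$ of $X$ carries an automorphic K\"ahler form.
\end{lemma}

\begin{proof}
By Hironaka's theorem (see \cite{BM}), the compact space $X_0$ is resolved by a finite sequence
\[
X=X_r\to\dots\to X_1\to X_0
\]
of blow-ups whose centres are smooth and lie over the singular locus of $X_0$. Let $\pi_j\colon\hat X_j\to\hat X_{j-1}$ be the induced maps of $A$-coverings. We view $O$ as a dense open subset of each $\hat X_j$. Smooth forms on a singular space are, as usual, local restrictions of smooth forms under embeddings in affine space. Using partitions of unity, choose an automorphic positive $(1,1)$-form $h_j$ on each $\hat X_j$. By (2) and cocompactness, $\omega\geq c_0h_0$ on $O$ for some $c_0>0$.

{\it Step 1: the centres lift to compact sets.} Let $Z$ be a connected component of the centre of $\pi_j$ in $\hat X_{j-1}$. It is smooth, hence irreducible. It is covered by the preimages of the countably many compact analytic sets in (1), and these preimages are compact and analytic. So $Z$ lies in one of them and is compact. Since $A$ is torsion-free and acts properly, it permutes the components of the centre freely, with finitely many orbits.

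{\it Step 2: a positive current.} Let $Z^0$ be the union of one component from each orbit, and let $E^0$ be the exceptional divisor over $Z^0$. The line bundle $\mathcal O(-E^0)$ is positive on the fibres of $\pi_j$ over $Z^0$, and is canonically trivial away from $E^0$. It therefore has a Hermitian metric whose curvature form $\beta^0$ has two properties. First, $\beta^0+R\,\pi_j^*h_{j-1}$ is positive near $E^0$ for large $R$. Second, the support of $\beta^0$ is compact and misses the rest of the exceptional divisor of $\pi_j$. The locally finite sum
\[
\beta_j:=\sum_{\alpha\in A}\alpha^{-1}\,\alpha^*\beta^0
\]
is automorphic and has smooth local potentials. Near each point of the exceptional divisor only one term is non-zero, and away from that divisor $\pi_j^*h_{j-1}$ is positive. By cocompactness there are $R_j,c_j'>0$ with
\[
\beta_j+R_j\,\pi_j^*h_{j-1}\geq c_j'h_j .
\]
Define inductively $\varepsilon_j:=c_{j-1}/R_j$ and $c_j:=\varepsilon_jc_j'$. Then
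\[
\Theta:=\omega+\sum_{j=1}^r\varepsilon_j\beta_j\geq c_rh_r\qquad\text{on }O.
\]
By (2), $\omega$ has smooth $H$-invariant local potentials on $U$, and these descend to continuous functions on $\hat X_0$. So near every point of the manifold $\hat X$ we can write $\Theta=\ddbar\varphi$ on $O$, with $\varphi$ continuous on a full neighbourhood of the point. Analytic sets are removable for continuous plurisubharmonic and pluriharmonic functions. Hence $\Theta$ extends to an automorphic closed current on $\hat X$ whose local potentials are continuous and strictly plurisubharmonic.

{\it Step 3: smoothing.} Take concentric coordinate balls $B\Subset B'\Subset B''$ in $\hat X$, such that $B''$ is disjoint from its translates, and write $\Theta=\ddbar\varphi$ on $B''$. Let $\varphi_\varepsilon$ be the standard convolutions of $\varphi$. Let $\rho$ be a smooth function equal to $1$ on $B$ and to $-1$ near $\partial B'$. Choose $\delta>0$ such that $\varphi_\varepsilon+\delta\rho$ is strictly plurisubharmonic near $\overline{B'}$ for all small $\varepsilon$. Then choose $\varepsilon$ with $|\varphi_\varepsilon-\varphi|<\delta/4$ there.

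On $B'$, replace $\varphi$ by a regularized maximum of $\varphi$ and $\varphi_\varepsilon+\delta\rho$ that agrees with the maximum when the two arguments differ by more than $\delta/2$. The new potential is continuous and strictly plurisubharmonic, and it equals $\varphi$ near $\partial B'$. It is smooth on $B$ and wherever $\varphi$ was smooth. We modify $\Theta$ on the translates of $B'$ so that it remains automorphic. The images of finitely many balls $B$ cover $X$, so after finitely many such steps we obtain a smooth automorphic K\"ahler form.
\end{proof}

\begin{theorem}\label{construction}
Consider an admissible datum, an integer $k\geq0$ and a homomorphism $t$ as in \eqref{twist}. There is a compact strict lcK manifold $X$ of complex dimension $\operatorname{rank}M_0+k$ with
\[
\pi_1(X)\cong\Gamma/\Tor(\Gamma),
\]
whose Lee class corresponds to the homomorphism $-\log\chi$. If $\Gamma$ is torsion-free and $t=0$, then $C/\Gamma$ is a retract of $X$.
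\end{theorem}

\begin{proof}
Put $\hat X_0:=Y/\ker\chi$ and $A:=\chi(\Gamma)\cong\Gamma/\ker\chi$. The stabilizers of points of $Y$ lie in $\ker\chi$, so $A$ acts freely on $\hat X_0$. The action is properly discontinuous and cocompact. Since $\Gamma$ acts freely on $Y^\circ$, the set $O:=Y^\circ/\ker\chi$ is smooth. Its complement is the union of the images of the compact hypersurfaces $D_a$. By Lemma \ref{orbifold}, the hypotheses of Lemma \ref{resolution} hold.

We obtain a resolution $X$ of $X_0=Y/\Gamma$ and an automorphic K\"ahler form $\hat\omega$ on the connected covering $\hat X$. If $f$ is a smooth positive automorphic function on $\hat X$, then $\hat\omega/f$ descends to an lcK metric on $X$ with Lee form $-d\log f$. Its periods are given by $-\log\chi$, which is not zero.

By Koll\'ar \cite[Theorem 7.8]{Ko}, a resolution of a normal analytic space with quotient singularities induces an isomorphism of fundamental groups. So $\pi_1(X)\cong\pi_1(X_0)\cong\Gamma/\Tor(\Gamma)$, by Lemma \ref{pione}.

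Finally, consider the composition $X\to Y/\Gamma\to P/\Gamma\to C/\Gamma$. If $t=0$, the map $x\mapsto((x,0,0),0)$ from $C$ to $Y^\circ$ is equivariant. The resolution is an isomorphism over $Y^\circ/\Gamma$, so this map induces a section of the composition.
\end{proof}

\subsection{Examples from totally real fields}

\begin{proof}[Proof of Theorem \ref{abelian}]
Let $K$ be a totally real field of degree $s+1$, with embeddings $\sigma_1,\dots,\sigma_{s+1}$. Take $M_0:=\mathcal O_K$. The embeddings identify $M_0\otimes\R$ with $V\oplus W$, where $V=\R^s$ and $W=\R$. Let $\Gamma:=\mathcal O_K^{*,+}\cong\Z^s$ be the group of totally positive units, let $L(u)$ be multiplication by $u$, and set
\[
C:=\R_{>0}^s,\qquad\chi(u):=\sigma_{s+1}(u)^{-2},\qquad N(x):=(x_1\cdots x_s)^{2/(2s+1)} .
\]
Write $l_i:=\log\sigma_i(u)$ for $i\leq s$. Since $u$ has norm one, it acts on $(\log x_i)_i$ as the translation by $(l_i+2\sum_jl_j)_i$. The vectors $(l_i)_i$ form a lattice in $\R^s$ by Dirichlet's unit theorem, and the linear map $(l_i)_i\mapsto(l_i+2\sum_jl_j)_i$ is invertible. This proves (A1).

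The unit $u$ multiplies $w$ by $\chi(u)^{1/2}$ and the product $x_1\cdots x_s$ by $\chi(u)^{s+1/2}$, which gives (A2). The Hessian of $(x_1\cdots x_s)^b$ is negative definite when $0<sb<1$. So (A3) holds for $1<p<(2s+1)/(2s)$.

We apply Theorem \ref{construction} with $k=n-s-1$ and $t=0$. As $\chi$ is injective, the lcK rank is $s$.
\end{proof}

\begin{corollary}
In every complex dimension $n\geq3$ there is a compact strict lcK manifold that is neither homotopy equivalent nor bimeromorphic to an lcK manifold with potential, a Kato manifold or an OT manifold.
\end{corollary}

\begin{proof}
Take $s=2$ in Theorem \ref{abelian}. The fundamental group is a bimeromorphic invariant of compact complex manifolds, and $\Z^2$ occurs in none of the three families: it has even first Betti number, it is not cyclic, and it is abelian.
\end{proof}

\section{Arbitrary fundamental groups}\label{secgroups}

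Let $K:=\Q(\sqrt5)$ and $\tau:=(1+\sqrt5)/2$, so that $\mathcal O_K=\Z[\tau]$. The Galois conjugate of $\tau$ is $\tau'=-1/\tau$. For $m\geq2$, consider the quadratic forms
\[
q:=-\tau x_0^2+x_1^2+\dots+x_m^2,\qquad q':=-\tau'x_0^2+x_1^2+\dots+x_m^2 .
\]
The first has signature $(m,1)$ and the second is positive definite. Let $C:=\{q<0,\ x_0>0\}\subset\R^{m+1}$, and let $\HH^m:=C\cap\{q=-1\}$ be real hyperbolic space. We denote by $\Delta_m$ the group of matrices with entries in $\mathcal O_K$ that preserve $q$ and $C$. It is classical that $\Delta_m$ acts properly discontinuously and cocompactly on $\HH^m$ (see \cite{BHC}).

\begin{lemma}\label{lorentz}
Let $\Delta\subset\Delta_m$ be a subgroup that acts cocompactly on $\HH^m$. There is an admissible datum with cone $C$ and
\[
\operatorname{rank}M_0=2m+2,\qquad\Gamma=\Delta\times\Z,\qquad\chi(g,j)=\tau^{4j}.
\]
It satisfies $C/\Gamma\cong(\HH^m/\Delta)\times S^1$.
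\end{lemma}

\begin{proof}
Take $M_0:=\mathcal O_K^{m+1}$. The two embeddings of $K$ identify $M_0\otimes\R$ with $V\oplus W$, where $V=W=\R^{m+1}$. We give $W$ the norm $|w|^2:=q'(w)$. Since $\tau^2$ is a unit, $L(g,j):=\tau^{2j}g$ belongs to $G\!L(M_0)$. Let $g'$ be the Galois conjugate of $g$. The action \eqref{action} is
\[
(g,j)\cdot(x,w)=(\tau^{6j}gx,\ \tau^{2j}g'w).
\]
Writing $C=\HH^m\times\R_{>0}$ gives (A1) and the description of $C/\Gamma$. The matrix $g'$ preserves $q'$, so (A2) holds with $N:=(-q)^{1/3}$.

For (A3), it is enough by invariance and homogeneity to compute the Hessian of $(y_0^2-y_1^2-\dots-y_m^2)^b$ at $(1,0,\dots,0)$. It is diagonal, with entries $2b(2b-1),-2b,\dots,-2b$, and so it is negative definite for $0<b<1/2$. Thus any $p\in(1,3/2)$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp}]
By Selberg's lemma, $\Delta_m$ has a torsion-free subgroup $\Delta$ of finite index. Put $B:=\HH^m/\Delta$, and apply Theorem \ref{construction} to the datum of Lemma \ref{lorentz}, with $k=0$ and $t=0$.
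\end{proof}

Let $\Delta_{\mathrm{dod}}$ be the group generated by the reflections in the faces of a regular right-angled dodecahedron in $\HH^3$. We need the following result.

\begin{theorem}[Panov-Petrunin \cite{PP}]\label{PPthm}
For every finitely presented group $G$ there is a subgroup $\Delta\subset\Delta_{\mathrm{dod}}$ of finite index such that the fundamental group of the topological space $\HH^3/\Delta$ is isomorphic to $G$.
\end{theorem}

\begin{lemma}\label{dodeca}
The dodecahedron can be placed so that $\Delta_{\mathrm{dod}}\subset\Delta_3$. Moreover, there is a homomorphism $\Delta_{\mathrm{dod}}\to(\Z/2)^3$ that is non-zero on every non-trivial element of finite order.
\end{lemma}

\begin{proof}
Let $\langle\cdot,\cdot\rangle_q$ be the symmetric bilinear form with $\langle x,x\rangle_q=q(x)$. The cyclic permutations of $(0,\pm1,\pm\tau)$ are the twelve vertices $y$ of a regular icosahedron. They satisfy $|y|^2=\tau+2$, and $y\cdot\tilde y=\tau$ when $y$ and $\tilde y$ are adjacent. The vectors $e_y:=(1,y)\in\mathcal O_K^4$ therefore have $q(e_y)=2$, and $\langle e_y,e_{\tilde y}\rangle_q=0$ for adjacent vertices.

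In the affine chart $x_0=1$, the inequalities $\langle x,e_y\rangle_q\leq0$ define a regular Euclidean dodecahedron. Each of its vertices is $q$-orthogonal to three pairwise orthogonal vectors $e_y$, so it lies in $C$. Hence we obtain a compact regular right-angled dodecahedron in $\HH^3$. The reflections in its faces are the maps $x\mapsto x-\langle x,e_y\rangle_q\,e_y$, which belong to $\Delta_3$.

Colour the faces with four colours, so that adjacent faces have different colours. Take as colours the vectors $(1,0,0)$, $(0,1,0)$, $(0,0,1)$, $(1,1,1)$ of $(\Z/2)^3$, any three of which are independent. The defining relations of $\Delta_{\mathrm{dod}}$ say that the generators are involutions and that adjacent ones commute. So sending each reflection to the colour of its face defines a homomorphism.

An element of finite order fixes a point of $\HH^3$. It is therefore conjugate to an element of a group generated by the reflections in three faces through a vertex. The homomorphism is injective on each such group.
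\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\Delta\subset\Delta_{\mathrm{dod}}\subset\Delta_3$ as in Theorem \ref{PPthm}. The elements of $\Delta$ with a fixed point in $\HH^3$ are exactly those of finite order. By Armstrong's theorem,
\[
\Delta/\Tor(\Delta)\cong\pi_1(\HH^3/\Delta)\cong G .
\]
Lemma \ref{lorentz} gives an admissible datum with $\Gamma=\Delta\times\Z$ and $\operatorname{rank}M_0=8$. Put $k:=n-8\geq3$, and let $t$ be the composition
\[
\Delta\times\Z\longrightarrow\Delta\longrightarrow(\Z/2)^3\hookrightarrow(\R/2\pi\Z)^k,
\]
where the middle map comes from Lemma \ref{dodeca}. Then $t$ satisfies \eqref{twist}. Theorem \ref{construction} provides a compact strict lcK manifold $X$ of complex dimension $n$ with
\[
\pi_1(X)\cong(\Delta\times\Z)/\Tor(\Delta\times\Z)\cong G\times\Z .
\]
Its Lee class is $-4\log\tau$ times the projection onto $\Z$.
\end{proof}

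\begin{remark}
In particular, the fundamental group of a compact lcK manifold need not be residually finite, and it may have unsolvable word problem. The bound $n\geq11$ comes from the construction: eight dimensions are taken by $\mathcal O_K^4$ and three by the twist $t$. We do not know whether Theorem \ref{main} holds for $3\leq n\leq10$.
\end{remark}

\end{document}
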